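\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{etheorem}{Embedding Theorem}
\theoremstyle{definition}
\newtheorem*{questions}{Questions}

\newcommand{\ov}{\overline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\gi}{\operatorname{girth}}
\newcommand{\di}{\operatorname{diam}}
\newcommand{\hth}[1]{\widehat{\Theta}_{#1}}
\newcommand{\oth}[1]{\overline{\Theta}_{#1}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}
\newcommand{\fr}{{\diamond}}
\newcommand{\st}{{\star}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{Finitely presented residually finite non-exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

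\begin{abstract}
We construct finitely presented residually finite groups that are not exact. Some of them embed coarsely into Hilbert space and others do not. The main tool is a Higman embedding theorem for residually finite groups, which answers a question of Rauzy.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group is \emph{exact} when its reduced $C^*$--algebra is exact. This property is equivalent to Yu's property A, passes to subgroups, and implies coarse embeddability into Hilbert space \cite{Yu,BO}. Non-exact groups were discovered by Gromov \cite{Gro}, and Sapir \cite{Sap} found examples among fundamental groups of closed aspherical manifolds. Osajda constructed non-exact groups that embed coarsely into Hilbert space \cite{Osa20}, and then residually finite non-exact groups \cite{Osa18}, solving \cite[Problem 10.4.6]{BO}. The latter groups are given by infinite presentations, and their relators are no obstruction to a coarse embedding, by \cite{AGS}. We strengthen the result of \cite{Osa18} in both respects.

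\begin{mtheorem}\leavevmode
\begin{enumerate}
\item There is a finitely presented residually finite group that does not embed coarsely into Hilbert space, nor into any uniformly curved Banach space. In particular, it is non-exact.
\item There is a finitely presented residually finite non-exact group that embeds coarsely into Hilbert space.
\end{enumerate}
\end{mtheorem}

As far as we know, (1) is new even with ``finitely generated'' in place of ``finitely presented'', and (2) is new even without residual finiteness.

Finite presentability comes from a general result. Following Rauzy \cite{Rau}, call a finitely generated group \emph{effectively residually finite} if some algorithm halts exactly on the words representing non-trivial elements, and then returns a homomorphism to a finite group that does not kill the element.

\begin{etheorem}
A finitely generated group $G$ embeds into a finitely presented residually finite group if and only if it is recursively presented and effectively residually finite. If, in addition, $G$ embeds coarsely into Hilbert space, then the larger group can be chosen to do so too.
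\end{etheorem}

Kharlampovich, Myasnikov and Sapir \cite{KMS} asked whether an unsolvable word problem is the only obstacle to embedding a residually finite group in this way. Rauzy \cite{Rau} showed that it is not. He observed that the condition in the theorem is necessary, and asked whether it is sufficient.

The obstruction in part (1) is a relative expander, in the spirit of Arzhantseva and Tessera \cite{AT}. We do not obtain genuine expanders, and our groups have torsion. So the following problems are left open.

\begin{questions}
Can the Cayley graph of a residually finite group contain an expander? Can a residually finite non-exact group have a finite classifying space?
\end{questions}

Here is an outline of the proof. We first build infinitely presented examples by the inductive scheme of \cite{Osa18}, making each choice algorithmically. For residual finiteness of the intermediate groups we use Wise's Malnormal Special Quotient Theorem. It allows us to replace a relator by any further normal cover, and we choose one with a spectral gap along the fibres.

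To embed $G=F/N$, with $F$ free, we encode an element of $G$ by its images in a sequence of finite quotients. A machine checks the edges of the Cayley graph in this encoding. It rejects an error in the $k$--th quotient after reading a bounded part of its input, and this is what makes the associated finitely presented module residually finite. The module contains a vector whose stabilizer in $F$ is $N$. We finish with a version of Higman's rope trick \cite{Hig} that preserves residual finiteness. Encoding machines in modules is an idea we take from \cite{KMS}. Running a computation forwards and then backwards goes back to Bennett \cite{Ben}, and deriving commutativity from finitely many relations to Baumslag \cite{Bau}.

Section~\ref{s:prel} collects the tools. Section~\ref{s:constr} contains the construction of the infinitely presented groups. In Section~\ref{s:emb}, which is independent of Section~\ref{s:constr}, we prove the Embedding Theorem and then deduce the Main Theorem.

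\section{Preliminaries}\label{s:prel}

\subsection{Residual finiteness}
A subgroup is \emph{separable} if it is an intersection of finite index subgroups. Retracts of residually finite groups are separable. So are finitely generated subgroups of virtually free groups, by M.~Hall's theorem \cite{Hall}. An HNN extension of a finite group, with finitely many stable letters, is virtually free and hence residually finite.

\begin{lemma}\label{l:eff}
Let $G$ be recursively presented and effectively residually finite. Then $G$ has solvable word problem, and there is a computable sequence of epimorphisms $\varphi_k\colon G\to F_k$ onto finite groups such that $\ker\varphi_{k+1}\subseteq\ker\varphi_k$ and $\varphi_k$ is injective on the ball of radius $k$.
\end{lemma}
\begin{proof}
Both the trivial and the non-trivial words can be enumerated. Let $\varphi_k$ be the product of the homomorphisms returned for all non-trivial words of length at most $2k$, and let $F_k$ be its image.
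\end{proof}

\subsection{Graphical small cancellation}\label{s:sc}
We use the conventions of \cite{Osa18}. Edges of graphs are labelled by a finite set $S$, labellings are reduced, covers carry the induced labelling, and paths do not backtrack. The group $\langle S\mid\hth1,\hth2,\ldots\rangle$ is the quotient of $F(S)$ by the labels of all closed paths in the finite connected graphs $\hth i$. A \emph{piece} is a labelled path with two occurrences in $\bigsqcup\hth i$ that do not differ by a label-preserving automorphism. The presentation is $C'(1/10)$ if each piece in $\hth i$ is shorter than $\gi(\hth i)/10$.

\begin{lemma}\label{l:sc}
Let $G$ be given by a graphical $C'(1/10)$ presentation.
\begin{enumerate}
\item Each $\hth i$ embeds isometrically into $\Cay(G,S)$.
\item Let $w$ be a non-empty cyclically reduced word that is trivial in $G$. Then some subword of a cyclic permutation of $w$ labels a subpath of a simple cycle $c$ in some $\hth i$, of length greater than $7|c|/10$.
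\end{enumerate}
\end{lemma}

For (1) see \cite[Lemma 2.15]{GS}. Part (2) is Greendlinger's lemma \cite[Chapter V]{LS}, applied to the diagrams of \cite[Lemma 2.13]{Gru}. By (2), a finite $C'(1/10)$ presentation defines a hyperbolic group, whose word problem is solved by Dehn's algorithm.

Let $\Lambda<\SL_2(\Z)$ be the free group generated by $a=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. For odd primes $p$ it maps onto $\SL_2(p)$. The resulting $4$--regular Cayley graphs are expanders, by Selberg's theorem \cite{Lub}. Their girth and diameter are both comparable to $\log p$, by \cite{Mar} and by expansion. Hence \cite[Theorem 2.7 and Remark 2.8]{Osa20} gives the following.

\begin{lemma}\label{l:label}
There are a finite set $S$ and a computable sequence $(\Theta_n)$ of such Cayley graphs, with girth tending to infinity and with reduced $S$--labellings, satisfying the following. No path in $\Theta_n$ of length at least $\gi(\Theta_n)/10$ has the same label as another path in $\bigsqcup_m\Theta_m$.
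\end{lemma}

We fix these graphs. Two lifts of a path to a normal cover differ by a deck transformation. So any finite connected normal covers $\hth n\to\Theta_n$ form a $C'(1/10)$ presentation, in which pieces of $\hth n$ are shorter than $\gi(\Theta_n)/10$.

\subsection{Special quotients and walls}
We call a group \emph{virtually special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex. Such groups are residually finite \cite{HW}.

\begin{theorem}[{\cite[Theorem 12.2]{Wise}, see also \cite{AGM}}]\label{t:msqt}
Let $G$ be hyperbolic and virtually special, and let $H<G$ be quasiconvex and malnormal. There is a finite index subgroup $\dot H<H$ such that $G/\langle\!\langle H'\rangle\!\rangle$ is hyperbolic and virtually special for every finite index normal subgroup $H'\lhd H$ contained in $\dot H$.
\end{theorem}

A \emph{wall} in a connected graph is a set of edges whose removal leaves exactly two components. The next result is used only for part (2) of the Main Theorem.

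\begin{theorem}[{\cite[Definition 5.1 and Theorem 5.6]{Osa20}, with $\beta=1/2$}]\label{t:walls}
Let $G=\langle S\mid\hth1,\hth2,\ldots\rangle$ be a $C'(1/10)$ presentation. Assume that the edges of each $\hth i$ are partitioned into walls, invariantly under label-preserving automorphisms. Let $P_i$ be the largest number of edges in a piece of $\hth i$, where now pieces may be connected subgraphs. Suppose there are homeomorphisms $\Phi,\Omega,\Delta$ of $[0,\infty)$ such that, for all $i$:
\begin{enumerate}
\item[(a)] distinct edges $e,e'$ of a wall satisfy $d(e,e')+1\geqslant\gi(\hth i)/2$;
\item[(b)] every geodesic $\gamma$ in $\hth i$ has at least $\Phi(|\gamma|)$ edges whose walls meet $\gamma$ in an odd number of edges;
\item[(c)] $\Phi(\frac25\gi\hth i)-6P_i\geqslant\Omega(\gi\hth i)$;
\item[(d)] $\gi\hth i\geqslant\Delta(\di\hth i)$.
\end{enumerate}
Then $G$ acts properly on a CAT(0) cubical complex, and so embeds coarsely into Hilbert space.
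\end{theorem}

\subsection{A spectral gap along fibres}
Let $Y$ be a finite right $\Lambda$--set. We view $Y\times\SL_2(p)$ as the Schreier graph of the diagonal action. Let $E$ be the operator that averages a function over each fibre $\{y\}\times\SL_2(p)$. It commutes with $\Lambda$. Related fibrations of Cayley graphs are used in \cite{AT,DK}.

\begin{lemma}\label{l:gap}
There is $c>0$ such that, for every $Y$, every prime $p>4|Y|$, and every $f\in\ell^2(Y\times\SL_2(p))$ with $Ef=0$,
\[\max_{x\in\{a,b\}}\|xf-f\|\geqslant c\|f\|.\]
In particular, $Y\times\SL_2(p)$ is connected if $Y$ is.
\end{lemma}
\begin{proof}
By expansion there is $\kappa>0$, independent of $p$, with the following property. If $v$ is a vector in a unitary representation of $\SL_2(p)$ and $v_0$ is its projection to the invariant vectors, then $\max_x\|xv-v\|^2\geqslant\kappa\|v-v_0\|^2$.

Let $\|f\|=1$. Regard $f$ as a Hilbert--Schmidt operator from $\ell^2(Y)$ to the space of functions on $\SL_2(p)$ with zero sum. Then $T=(ff^*)^{1/2}$ has rank at most $|Y|$ and $\|T\|_2=1$. Let $T_0$ be the average of the conjugates of $T$ under $\SL_2(p)$. Eigenspaces of $T_0$ are subrepresentations without invariant vectors. By Frobenius' bound they have dimension at least $(p-1)/2\geqslant2|Y|$. Hence
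\[\|T_0\|_2^2=\operatorname{tr}(TT_0)\leqslant\|T\|_1\|T_0\|_{\rm op}\leqslant|Y|^{1/2}(2|Y|)^{-1/2}\|T_0\|_2.\]
So $\|T_0\|_2^2\leqslant1/2$, and $\|T-T_0\|_2^2\geqslant1/2$. For some $x\in\{a,b\}$ the Powers--St{\o}rmer inequality \cite{PS} now gives
\[\kappa/2\leqslant\|xTx^{-1}-T\|_2^2\leqslant\|(xf)(xf)^*-ff^*\|_1\leqslant2\|xf-f\|.\qedhere\]
\end{proof}

A Banach space $\mathcal B$ is \emph{uniformly curved} \cite{Pis} if for each $\varepsilon>0$ there is $\delta>0$ with the following property. Whenever an operator has norm at most $1$ on $L^1$ and $L^\infty$, and at most $\delta$ on $L^2$, it has norm at most $\varepsilon$ on $L^2(\mathcal B)$. Hilbert spaces and the spaces $L^q$, $1<q<\infty$, are examples.

\begin{lemma}\label{l:poin}
For every uniformly curved $\mathcal B$ there is a constant $C$ such that, for $p>4|Y|$, every $1$--Lipschitz map $\eta\colon Y\times\SL_2(p)\to\mathcal B$ satisfies $\|\eta-E\eta\|\leqslant C$. The norm is the $L^2$--norm for the uniform probability measure.
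\end{lemma}
\begin{proof}
Put $A=\frac12+\frac18(a+a^{-1}+b+b^{-1})$. By Lemma~\ref{l:gap}, the operator $\frac12A^k(1-E)$ has norm at most $(1-c^2/8)^k$ on $L^2$. It is a contraction on $L^1$ and $L^\infty$. So there is $k$, depending only on $\mathcal B$, such that $A^k(1-E)$ has norm at most $1/2$ on $L^2(\mathcal B)$. As $\|\eta-A^k\eta\|\leqslant k$, we get
\[\|(1-E)\eta\|\leqslant\|(1-E)(\eta-A^k\eta)\|+\|A^k(1-E)^2\eta\|\leqslant2k+\tfrac12\|(1-E)\eta\|.\]
Take $C=4k$.
\end{proof}

\section{The construction}\label{s:constr}

We choose finite normal covers $\hth n\to\Theta_n$ by induction, and write $G_n=\langle S\mid\hth1,\ldots,\hth n\rangle$. Each $\hth n$ is obtained from a finite connected normal cover $\oth n\to\Theta_n$ in one of two ways, the same for all $n$.
\begin{itemize}
\item[] \emph{Type I.} $\hth n=\oth n\times\SL_2(p)$, where $p>4|\oth n|$ is a prime and the vertex set of $\oth n$ is viewed as a $\Lambda$--set.
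\item[] \emph{Type II.} $\hth n$ is the $\Z_2$--homology cover of $\oth n$. Here $\gi\oth n$ must exceed $48$ times the number of edges of $\Theta_n$ and, for $n>1$, also $2\di\hth{n-1}$.
\end{itemize}
In both cases $\hth n$ is a connected normal cover of $\Theta_n$. Every finite connected cover of $\Theta_n$ is covered by one of Type I and by one of Type II. Type II is essentially the choice made in \cite{Osa18}.

Together with $\hth n$ we compute a homomorphism $\varphi_n\colon G_n\to F_n$ to a finite group. We require, for every $n$:
\begin{enumerate}
\item[$(A_n)$] $\hth n$ is of the chosen type;
\item[$(B_n)$] $G_n$ is virtually special;
\item[$(C_n)$] $\varphi_j$ factors through $G_n$ for all $j<n$;
\item[$(D_n)$] $\varphi_n$ kills no non-trivial element of $G_n$ of length at most $n$.
\end{enumerate}

\subsection{Induction basis}
The group $G_0=F(S)$ is the fundamental group of a finite graph, so it is hyperbolic and virtually special. Nothing else is needed for $n=0$.

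\subsection{Inductive step}
Suppose the construction has been carried out up to $n-1$. Let $T$ be the universal cover of $\Theta_n$, and map it to $\Cay(G_{n-1},S)$ preserving labels and base points. Let $H_n$ be the image of $\pi_1(\Theta_n)$ in $G_{n-1}$.

\begin{lemma}\label{l:maln}
The tree $T$ embeds as a convex subgraph. The group $H_n$ is isomorphic to $\pi_1(\Theta_n)$, and is quasiconvex and malnormal in $G_{n-1}$.
\end{lemma}
\begin{proof}
Let $c$ be a simple cycle in $\hth m$, with $m<n$. We use two facts. By Lemma~\ref{l:label}, a subpath of $c$ whose label is read in $T$ is shorter than $|c|/10$. A subpath of $c$ whose label is geodesic in $G_{n-1}$ has length at most $|c|/2$. Consequently:
\begin{itemize}
\item[$(*)$] a subword $\sigma$ given by Lemma~\ref{l:sc}(2) is not a concatenation of one geodesic word and at most two words read in $T$.
\end{itemize}

Let $\alpha$ be a path in $T$, and let $u$ be a geodesic joining the endpoints of its image. Suppose their labels differ. Cyclic cancellation turns $\alpha u^{-1}$ into a non-empty cyclically reduced relation $\alpha'u'^{-1}$. Here $\alpha'$ is a subpath of $\alpha$, and $u'$ is a possibly trivial geodesic with the same endpoints. By $(*)$, the subword $\sigma$ contains all of $\alpha'$. But then $|\sigma|\leqslant2|\alpha'|<|c|/5$, a contradiction. So $T$ embeds as a convex subgraph. Thus $H_n\cong\pi_1(\Theta_n)$, and $H_n$ is quasiconvex because it acts cocompactly on $T$.

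Now let $1\neq x\in H_n\cap gH_ng^{-1}$. Then $x$ has infinite order and preserves $T$ and $gT$. Take a shortest path $u$ from $T$ to $gT$, with endpoints $v$ and $v'$. Let $\alpha\subset T$ join $v$ to $x^kv$, and let $\beta\subset gT$ join $v'$ to $x^kv'$. For large $k$ both are longer than all simple cycles in $\hth1,\ldots,\hth{n-1}$.

If $u$ is non-trivial, then by its minimality the closed path $\alpha\,(x^ku)\,\beta^{-1}u^{-1}$ has cyclically reduced label. The subword $\sigma$ contains neither $\alpha$ nor $\beta^{-1}$, which contradicts $(*)$. So $v=v'$, and $\alpha=\beta$ by convexity. For large $k$, Lemma~\ref{l:label} shows that the paths $\alpha$ and $g^{-1}\alpha$ of $T$ have the same projection to $\Theta_n=H_n\backslash T$. Hence $g\in H_n$.
\end{proof}

Let $\dot H_n$ be given by Theorem~\ref{t:msqt}. Its intersection with the kernels of the $\varphi_j$, $j<n$, has finite index in $H_n$. Any cover of the chosen type whose fundamental group lies in this intersection satisfies $(A_n)$, $(B_n)$ and $(C_n)$.

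Such a cover can be found by an algorithm. Conditions $(A_n)$ and $(C_n)$ are decidable for a given cover. If $(B_n)$ holds, this can be confirmed by a finite search through finite index subgroups, compact special cube complexes and Tietze transformations. We run these searches for all covers in parallel, and let $\hth n$ be the first that succeeds. The group $G_n$ is then hyperbolic and residually finite, so a further search finds $\varphi_n$ satisfying $(D_n)$.

\subsection{The limit group}
Put $G=\langle S\mid\hth1,\hth2,\ldots\rangle$.

\begin{theorem}\label{t:limit}
The group $G$ is recursively presented, effectively residually finite and non-exact. For Type I it does not embed coarsely into any uniformly curved Banach space. For Type II it embeds coarsely into Hilbert space.
\end{theorem}
\begin{proof}
The presentation is computable. Each $\varphi_n$ factors through $G$. By $(D_n)$, a word $w$ of length $n$ is non-trivial in $G$ exactly when $\varphi_n(w)\neq1$. So $G$ is effectively residually finite. By Lemma~\ref{l:sc}(1), its Cayley graph contains isometrically $4$--regular graphs of unbounded girth. Thus $G$ is non-exact \cite{Wil}.

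\emph{Type I.} Suppose that $\eta\colon G\to\mathcal B$ is a coarse embedding into a uniformly curved space. Rescale it to be $1$--Lipschitz and restrict it to $\hth n$. By Lemma~\ref{l:poin}, at least half of some fibre $\{y\}\times\SL_2(p)$ is mapped into a ball of radius $2C$. The sizes of the fibres tend to infinity. But preimages of balls of radius $2C$ have uniformly bounded diameter, hence uniformly bounded size. This is a contradiction.

\emph{Type II.} We apply Theorem~\ref{t:walls}. The walls of $\hth n$ are the preimages of the edges of $\oth n$; see \cite{AGS}. Put $g_n=\gi\oth n$ and $d_n=\di\hth n$. A closed path in $\hth n$ projects to one that crosses each edge an even number of times. It follows that $\gi\hth n=2g_n$ and $d_n\geqslant g_n$. Two distinct edges $e,e'$ of a wall give an essential loop in $\oth n$ of length at most $d(e,e')+1$, so (a) holds.

Let $\gamma$ be a geodesic in $\hth n$. Let $O$ be the set of edges that its projection crosses an odd number of times. Either $O$ contains a cycle, or it is a path that lifts to a path with the same endpoints as $\gamma$. Hence $|O|\geqslant\min(g_n,|\gamma|)$.

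Let $\Phi$ be the piecewise linear function with $\Phi(0)=0$, $\Phi(g_n/2)=g_n/4$ and $\Phi(d_n)=g_n/2$. It is a homeomorphism because $g_n>2d_{n-1}$. It satisfies (b), and (d) holds with $\Delta=\Phi$. Finally, a piece of $\hth n$ projects injectively to $\Theta_n$, so $6P_n\leqslant g_n/8$. This gives (c) with $\Omega(t)=t/16$.
\end{proof}

\section{The embedding}\label{s:emb}

In this section $G=F/N$ is any infinite, recursively presented, effectively residually finite group, where $F$ is free with a finite basis $S$. Let $\varphi_k\colon G\to F_k$ be as in Lemma~\ref{l:eff}, and let $N_k$ be the kernel of $F\to F_k$. All actions are on the right.

\subsection{Codes and machines}
We consider finitely supported binary sequences indexed by $F_1\sqcup F_2\sqcup\cdots$, listed in a computable order, one group after another. The part indexed by $F_k$ is the $k$--th \emph{block}. A finite word is regarded as a sequence by appending zeros.

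The \emph{code} $\xi(g)$ of $g\in G$ has ones exactly at the positions $\varphi_k(g)\in F_k$, for $1\leqslant k\leqslant|g|$. Codes have two properties.
\begin{enumerate}
\item[(X1)] The first $k$ blocks of $\xi(g)$ determine $\varphi_k(g)$. In particular $\xi$ is injective.
\item[(X2)] If $x$ is not a code, then for some $k$ no code agrees with $x$ on the first $k$ blocks.
\end{enumerate}
For (X1), if the $k$--th block vanishes then the earlier blocks give $|g|$ and $\varphi_{|g|}(g)$, hence $g$. For (X2), take $k$ such that $x$ vanishes from the $k$--th block on.

For $s\in S$, call a pair $(x,y)$ \emph{$(s,k)$--admissible} if it agrees on the first $k$ blocks with $(\xi(g),\xi(gs))$ for some $g$. This is decidable. Indeed, there are finitely many $g$ with $|g|\leqslant k$. For the other $g$ these blocks depend only on $\varphi_k(g)$, which takes every value since $G$ is infinite.

Let $B=\{0,1\}^2$. A word in $B^*$ represents a pair $(x,y)$. We use Turing machines that read such a word from left to right, and whose working space consists of the cells read so far. A cell is a letter of $B'=B\times\Xi$, where $\Xi$ is a finite work alphabet with a blank $\square$. A \emph{configuration} is a word
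\[\lm\,u\,q\,v\,\fr\,w\,\rmk\qquad(u,v\in B'^*,\ w\in B^*),\]
where $q$ is a state and $\fr$ marks the beginning of the unread letters. Its \emph{input} consists of the $B$--components of $uv$, followed by $w$. Instructions have the forms
\[q\alpha\to\alpha'q',\qquad\beta q\alpha\to q'\beta\alpha',\qquad\beta q\fr\to q'\beta\fr,\qquad q\fr b\to(b,\square)q'\fr.\]
Here $\alpha,\alpha',\beta\in B'$ and $b\in B$, and $\alpha,\alpha'$ have the same $B$--component. So the input never changes. Machines are deterministic: at most one instruction applies to a configuration.

\begin{lemma}\label{l:machine}
For each $s\in S$ there is a machine with initial configurations $\lm q_s^-\fr w\rmk$ and accepting configurations $\lm uq_s^+\fr\rmk$, to which no instruction applies, such that:
\begin{enumerate}
\item[(M1)] every accepted input represents $(\xi(g),\xi(gs))$ for some $g$;
\item[(M2)] for every $g$, some input representing $(\xi(g),\xi(gs))$ is accepted;
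\item[(M3)] for every $k$ there is $L$ such that, on any input that is not $(s,k)$--admissible, the machine halts without accepting after reading at most $L$ letters.
\end{enumerate}
\end{lemma}
\begin{proof}
The machine works in stages $j=1,2,\ldots$. It reads a further letter whenever it needs more space, and halts if none is left. At stage $j$ it decides, from the first $j$ blocks, whether the input is $(s,j)$--admissible. If not, it halts. If so, and one of the two $j$--th blocks is non-zero, it goes on to stage $j+1$. Otherwise it checks that all letters already read beyond these blocks are $(0,0)$, and halts if not. It then moves to $\fr$ and enters the state $q_s^+$. In this state it only reads letters $(0,0)$.

A code vanishes after its first zero block, which gives (M1). Appending enough letters $(0,0)$ to the input gives (M2). The first $k$ stages use an amount of space bounded in terms of $k$. On an input that is not $(s,k)$--admissible the machine either halts during these stages or enters $q_s^+$. In the latter case it halts at a non-zero letter lying in the first $k$ blocks. This gives (M3).
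\end{proof}

\subsection{A rewriting system}
Take the machines above with disjoint sets of states. Let $A=B\sqcup B'\sqcup\{\lm,\rmk,\fr\}$. We use one \emph{idle} state $\iota$, and \emph{active} states $(q,\varepsilon)$, where $q$ is a state of one of the machines and $\varepsilon\in\{0,1\}$. From now on a \emph{word} consists of letters of $A$ and exactly one of these states. For $b=(i,j)\in B$ put $\bar b=(j,i)$. The rules are:
\begin{enumerate}
\item[(R1)] $\iota b\to b\iota$, \ $\iota(i,j)\to\iota(i,1-j)$, and the \emph{padding rule} $\iota\rmk\to\iota(0,0)\rmk$;
\item[(R2)] $\lm\iota\to\lm(q_s^-,\varepsilon)\fr$;
\item[(R3)] for each $\varepsilon$, a copy of every instruction, except that for $\varepsilon=1$ the reading instructions become $(q,1)\fr\bar b\to(b,\square)(q',1)\fr$;
\item[(R4)] $(q_s^+,0)\fr\rmk\to(q_s^+,1)\fr\rmk$.
\end{enumerate}
Rule (R4) has \emph{weight} $s\in F$, and the others have weight $1$. Applications of rules are the directed edges of a graph on the set of words. Paths and components ignore the directions. The weight of a path is the product of the weights of its edges, inverted for edges traversed backwards.

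Call a word \emph{complete} if it has one of the forms
\[\lm u\iota v\rmk\quad(u,v\in B^*),\qquad\lm u(q,\varepsilon)v\fr w\rmk\quad(u,v\in B'^*,\ w\in B^*).\]
A word has at most one complete subword. If $c$ is complete and $\ell,r\in A^*$, then a rule applied to $\ell cr$, in either direction, acts inside $c$ and leaves it complete.

An active complete word has an \emph{underlying configuration}: forget $\varepsilon$ and, if $\varepsilon=1$, replace each unread letter $b$ by $\bar b$. Rules (R3) act on it as the instructions, and (R4) does not change it. If its input is $(x,y)$, the \emph{content} $\nu(c)$ of the word is $x$ for $\varepsilon=0$ and $y$ for $\varepsilon=1$. The content of an idle complete word is the sequence of first coordinates of $uv$. Only (R4) can change the content.

A complete word is \emph{genuine} if it is idle, or if its underlying configuration is connected to an initial one by instructions and their inverses. All rules preserve this property in both directions. By determinism, a configuration connected to a halting configuration leads to it. We obtain two facts.
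\begin{enumerate}
\item[(G1)] Genuine words with the same content are joined by edges of weight $1$.
\item[(G2)] An edge of weight $s$ between genuine words leads from content $\xi(g)$ to content $\xi(gs)$ for some $g$, and every $g$ occurs.
\end{enumerate}
Indeed, (R2) and (R3) join a genuine word to an idle one, and (R1) joins any two idle complete words with the same content. Fact (G2) follows from (M1) and (M2). Therefore the genuine words whose content is a code form one component, which we call $\cC_0$.

Let $\cU_k$ consist of the genuine words, together with the active complete words whose input is $(s,k)$--admissible. Here $s$ is the index of the machine to which the state belongs. \emph{Regular} will mean recognized by a finite automaton.

\begin{lemma}\label{l:U}
The set $\cU_k$ is regular and is a union of components. The ends of any edge of weight $s$ in $\cU_k$ have $(s,k)$--admissible input.
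\end{lemma}
\begin{proof}
Rules (R3) and (R4) preserve the input, and the other edges between complete words have genuine ends. So $\cU_k$ is a union of components. The last assertion follows from (G2).

The idle complete words form a regular set, and so do the active ones with admissible input. It remains to recognize the genuine words with inadmissible input. Choose $L$ as in (M3) for all $s$, and at least the total length of the first $k$ blocks. The initial configuration with a given inadmissible input leads to a halting configuration $c_\infty$ in which at most $L$ letters have been read. A word with this input is genuine exactly when its underlying configuration leads to $c_\infty$. The number of letters read never decreases. So such a genuine word has at most $L$ cells, and whether a word with at most $L$ cells is of this kind depends only on its prefix up to the $(L+1)$--st input letter. This is a regular condition.
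\end{proof}

\begin{lemma}\label{l:comp}
Every component is of one of the following kinds:
\begin{enumerate}
\item[(a)] $\ell\cC_0r$, with $\ell,r\in A^*$;
\item[(b)] a regular set in which all edges have weight $1$;
\item[(c)] a finite set.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the component contains $\ell cr$ with $c$ genuine. If $x=\nu(c)$ is a code, we are in case (a). Otherwise, by (G1) and (G2), the component is $\ell\cC r$, where $\cC$ is the set of genuine words with content $x$, and all weights are $1$. For $k$ as in (X2) we have $\cC=\{c'\in\cU_k:\nu(c')=x\}$, which is regular.

Suppose now that no word of the component has a genuine subword. Every rule except padding preserves length, provided that we subtract $1$ from the length of active words. So if padding never occurs, the component is finite. Otherwise the component contains a word $\ell u\iota\rmk r$, where $u\in B^*$ and $\ell$ does not end in a letter of $B$. Also $\ell$ does not end in $\lm$, as there is no genuine subword. So only (R1) can ever be applied. The component consists of the words $\ell u'\iota v'\rmk r$ such that $u'v'\in B^*$ has the same first coordinates as $u$, up to final zeros. This is case (b).
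\end{proof}

Let $X$ be the set of pairs $(c,f)$, with $c$ a word and $f\in F$, modulo the identifications $(c,wf)\sim(c',f)$ for all edges $c\to c'$ of weight $w$. The group $F$ acts on $X$ through the second coordinate. For $a\in A$ we also have the operators $[c,f]\mapsto[ac,f]$ and $[c,f]\mapsto[ca,f]$. These three families of maps commute with each other. A \emph{finite quotient} of $X$ is a finite quotient set to which all of them descend.

Put $x_0=[\lm\iota\rmk,1]$. The orbit $x_0F$ consists of the points lying over $\cC_0$. By (G1) and (G2), the weights of closed paths in $\cC_0$ based at $\lm\iota\rmk$ are exactly the weights of closed paths in the Cayley graph of $G$. So the stabilizer of $x_0$ in $F$ is $N$.

\begin{lemma}\label{l:X}
Each of the following holds in a suitable finite quotient $x\mapsto\bar x$ of $X$:
\begin{enumerate}
\item two given distinct points have distinct images;
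\item a given point outside $x_0F$ has its image outside $\bar x_0F$;
\item for a given $k$, the stabilizer of $\bar x_0$ in $F$ lies in $N_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{test} is a map $h$ from the set of words to a finite $F$--set, with regular fibres, such that $h(c')=h(c)w$ for each edge $c\to c'$ of weight $w$. It induces a map on $X$ by $h[c,f]=h(c)f$. Identify two points of $X$ if $h$ takes the same value on them after attaching any $\ell,r\in A^*$ on the left and on the right. Since regular languages have finite syntactic monoids, this gives a finite quotient of $X$, through which $h$ factors. So it suffices to find enough tests. Below, $*$ is an extra point fixed by $F$, and each test equals $*$ wherever we do not define it.

Let $\cC$ be of kind (b) or (c), and let $c_0\in\cC$. The weights of closed paths at $c_0$ form a finitely generated subgroup $I<F$, and the points over $\cC$ correspond to the cosets $If$. Let $I'\supseteq I$ have finite index in $F$. For $c\in\cC$ put $h(c)=I'w$, where $w$ is the weight of a path from $c_0$ to $c$. This is a test. By Hall's theorem these tests distinguish the points over $\cC$. They also distinguish $\cC$ from all other components.

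Now let $\cC=\ell\cC_0r$. If $c\in\cU_k$ and $\nu(c)$ agrees with $\xi(g)$ on the first $k$ blocks, put $h_k(\ell cr)=\varphi_k(g)$. This is well defined by (X1), and it is a test by Lemma~\ref{l:U}. The points over $\cC$ correspond to the elements $g\in G$, and $h_k$ takes the value $\varphi_k(g)$ at such a point. So the tests $h_k$ distinguish these points, and they give (3). They equal $*$ on all other components of kind (a).

Thus for any two components some test equals $*$ throughout one of them and nowhere on the other. This proves (2) and completes the proof of (1).
\end{proof}

\subsection{A module}
Let $M$ be the $\Z_2$--vector space with basis $X$. It is a module over $\Z_2\langle A\rangle\otimes\Z_2\langle A\rangle\otimes\Z_2[F]$. It is finitely presented, with one generator for each state and one relation for each rule. We now replace the two free algebras by group algebras.

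Let $W$ be the free product of groups of order two indexed by $A\sqcup\{\st\}$, and put $Q=W\times W\times F$. This group is finitely presented and residually finite.

\begin{lemma}\label{l:V}
There are a finitely presented $\Z_2[Q]$--module $V$ and $m\in V$ whose stabilizer in $F$ is $N$, such that the three assertions of Lemma~\ref{l:X} hold for $V$, $m$ and finite quotient modules of $V$.
\end{lemma}
\begin{proof}
In $R=\Z_2[W]$, let each letter stand for $1$ plus the corresponding involution. Then $R$ is the free algebra on $A\sqcup\{\st\}$ modulo the squares of the letters. It has a basis of monomials with no two equal consecutive letters. The right module $J=\st R\cong R/\st R$ is finitely presented.

Let $a\in A$ act on $J$ by left multiplication by $\st a$. Call a basis monomial of $J$ a \emph{tail} if it has no prefix $\st a\st$. Each basis monomial of $J$ is uniquely of the form $\st a_1\cdots\st a_j\tau$ with $\tau$ a tail. So $J$ is a free left $\Z_2\langle A\rangle$--module on the tails. Put
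\[V=M\otimes_{\Z_2\langle A\rangle\otimes\Z_2\langle A\rangle}(J\otimes J),\qquad m=x_0\otimes\st\otimes\st.\]
Tensoring a finite presentation of $M$ shows that $V$ is the cokernel of a map between finite direct sums of copies of $J\otimes J\otimes\Z_2[F]$. So it is a finitely presented $\Z_2[Q]$--module. It has a basis $x\otimes\tau\otimes\tau'$, with $x\in X$ and $\tau,\tau'$ tails, and $F$ permutes this basis through its action on $X$.

A tail of length at least $3$, multiplied on the right by a letter, gives zero or a longer tail. So, for $L\geqslant2$, we get a finite quotient module by replacing $X$ with a finite quotient $\ov X$ and killing all tails longer than $L$. Its basis consists of the elements $\bar x\otimes\tau\otimes\tau'$ with $|\tau|,|\tau'|\leqslant L$. By Lemma~\ref{l:X}(1), any finitely many basis elements of $V$ map to distinct basis elements in some such quotient. This proves (1). It also proves (2), except for vectors $x\otimes\st\otimes\st$, for which we use Lemma~\ref{l:X}(2). Finally, (3) follows from Lemma~\ref{l:X}(3).
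\end{proof}

\subsection{A finitely presented group}
Let
\[\Gamma=\langle Q\times Q,\ e_1,e_2\mid e_1\text{ and }e_2\text{ commute with }(q,q)\text{ for all }q\in Q\rangle.\]
This is a finitely presented HNN extension. It is residually finite: a reduced word stays reduced when $Q$ is replaced by a suitable finite quotient. We view $F$ as a subgroup of $Q\times1$. It is a retract of $\Gamma$, hence separable.

The group $\Gamma$ acts on $U=V\oplus V$. The subgroup $Q\times Q$ acts coordinatewise, and
\[(v,v')e_1=(v,v+v'),\qquad(v,v')e_2=(v+v',v').\]
We identify $m$ with $(m,0)$. The assertions of Lemma~\ref{l:V} hold for $U$ and its finite quotients $\ov V\oplus\ov V$.

\begin{lemma}\label{l:H}
The group $H=U\rtimes\Gamma$ is finitely presented.
\end{lemma}
\begin{proof}
Take a finite presentation of $\Gamma$. For each generator $y$ of $V$ add two involutions $y,y'$. Impose the following finitely many relations, all of which hold in $H$:
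\begin{itemize}
\item $y$ commutes with $1\times Q$, and $y'$ commutes with $Q\times1$;
\item $y$ commutes with $z'$, for all generators $y,z$ of $V$;
\item $y^{e_1}=yy'$, \ $y'^{e_1}=y'$, \ $y^{e_2}=y$, \ $y'^{e_2}=yy'$;
\item the defining relations of $V$, written once in the elements $y(q)=y^{(q,1)}$ and once in the elements $y'(q)=y'^{(1,q)}$.
\end{itemize}
Conjugating by $(q,r)$ shows that $y(q)$ commutes with $z'(r)$. Conjugating by $(q,q)$ shows that the third line holds for $y(q)$ and $y'(q)$.

Now conjugate $[y(q),z'(r)]=1$ by $e_1$. We find that $y(q)y'(q)$ commutes with $z'(r)$, hence so does $y'(q)$. Using $e_2$ in the same way, $y(q)$ commutes with $z(r)$. So the elements $y(q),y'(q)$ generate an abelian normal subgroup of exponent $2$. By the last line it is a quotient of $V\oplus V$. The natural map to $H$ is therefore an isomorphism.
\end{proof}

The group $H$ acts affinely and transitively on the set $U$, and the stabilizer of $0$ is $\Gamma$. Let $H$ permute involutions $t_u$, $u\in U$, accordingly, and put
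\[K=\Big(\mathop{\ast}_{u\in U}\langle t_u\rangle\Big)\rtimes H\ \cong\ H\ast_\Gamma(\Gamma\times\Z_2).\]
This group is finitely presented. Put $t=t_m$ and $D=\langle F,tFt\rangle$. The group $D$ consists of the products $t_{mg_1}\cdots t_{mg_{2j}}f$, with $f\in F$ and $g_i\in G$; the notation makes sense because the stabilizer of $m$ is $N$. Define $\psi\colon D\to G$ by
\begin{equation}\label{e:psi}
\psi(t_{mg_1}\cdots t_{mg_{2j}}f)=g_1^{-1}g_2\cdots g_{2j-1}^{-1}g_{2j}\cdot fN.
\end{equation}
This formula respects the cancellation of $t_ut_u$ and the relation $f^{-1}t_{mg}f=t_{mgf}$. So $\psi$ is a homomorphism. It satisfies $\psi(f)=fN$ and $\psi(tft)=1$ for $f\in F$.

\begin{lemma}\label{l:K}
For every finite set $Z\subset K$ and every $k$, there is a finite quotient $K\to\widehat K$ with the following properties, where $\widehat D$ is the image of $D$:
\begin{enumerate}
\item non-trivial elements of $Z$ remain non-trivial;
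\item elements of $Z\setminus D$ are mapped outside $\widehat D$;
\item $\varphi_k\psi$ factors through $\widehat D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a finite quotient $\ov U$ of $U$, and a finite quotient $\ov\Gamma$ of $\Gamma$ through which the action on $\ov U$ factors. Then $K$ maps onto the virtually free group
\[\ov K=\Big(\mathop{\ast}_{u\in\ov U}\langle t_u\rangle\Big)\rtimes(\ov U\rtimes\ov\Gamma).\]
We first arrange (1)--(3) in $\ov K$. Each of them survives refining $\ov U$ and $\ov\Gamma$, so we may treat them separately.

Write an element of $Z$ as $t_{u_1}\cdots t_{u_j}h$, with $h\in H$ and $u_i\neq u_{i+1}$. We may keep distinct $u_i$ distinct, and keep $h$ non-trivial if it is. This gives (1). The element lies outside $D$ exactly when $j$ is odd, or some $u_i\notin mF$, or $h\notin F$. The image $\ov D$ has the analogous description in $\ov K$. Each of the three conditions can be preserved, by Lemma~\ref{l:V} and the separability of $F$ in $\Gamma$. This gives (2).

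For (3), choose $\ov U$ so that the stabilizer of $\bar m$ in $F$ lies in $N_k$. Then $\varphi_k$ is well defined on the orbit $\bar mF$ and on the image of $F$ in $\ov\Gamma$. So formula \eqref{e:psi} defines a homomorphism $\ov\psi\colon\ov D\to F_k$ through which $\varphi_k\psi$ factors.

The subgroups $\ov D$ and $\ker\ov\psi$ of $\ov K$ are finitely generated, hence separable. Choose a finite quotient $\widehat K$ of $\ov K$ that preserves (1) and (2), and separates $\ker\ov\psi$ from representatives of its other cosets in $\ov D$. Then $\ov\psi$ factors through $\widehat D$.
\end{proof}

\subsection{Proof of Embedding Theorem}
Necessity is observed in \cite{Rau}: for a finitely presented group one can enumerate the relations and the homomorphisms to finite groups, and both conditions pass to finitely generated subgroups. For sufficiency we may assume that $G$ is infinite. It embeds into the HNN extension
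\[G^\sharp=\langle K\times G,\ z\mid z^{-1}(d,1)z=(d,\psi(d))\text{ for }d\in D\rangle.\]

\emph{The group $G^\sharp$ is finitely presented.} Let $f\mapsto f'$ be an isomorphism of $F$ onto a copy $F'$. To a finite presentation of $K\times F'$ add the letter $z$ and the relations
\[z^{-1}sz=ss',\qquad z^{-1}(tst)z=tst\qquad(s\in S).\]
The same relations follow for all $f\in F$. An element $n\in N$ fixes $m$, so $n=tnt$. Hence $nn'=z^{-1}nz=n$, that is, $n'=1$. Thus the relations of $G$ hold in $F'$, and we have a presentation of $G^\sharp$.

\emph{The group $G^\sharp$ is residually finite.} Write a non-trivial element in reduced form, with coefficients $(\kappa_i,g_i)\in K\times G$. A coefficient lies outside $D\times1$ exactly when $\kappa_i\notin D$ or $g_i\neq1$. It lies outside the graph of $\psi$ exactly when $\kappa_i\notin D$, or $\kappa_i\in D$ and $g_i\neq\psi(\kappa_i)$. Choose $k$ such that $\varphi_k$ preserves all these inequalities in $G$. Apply Lemma~\ref{l:K} to this $k$ and the set of the $\kappa_i$.

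By (3), the group $G^\sharp$ maps to the analogous HNN extension of the finite group $\widehat K\times F_k$. By (1), (2) and the choice of $k$, the image of our element is reduced and non-trivial. The target is virtually free, so the element survives in a finite quotient.

\emph{Coarse embeddings.} The class of countable exact groups contains free and abelian groups, and is closed under extensions, amalgams and HNN extensions \cite{Gue}. So $\Gamma$, $H$ and $K$ are exact. Coarse embeddability into Hilbert space is preserved by direct products and HNN extensions \cite{DG,Gue}. It therefore passes from $G$ to $G^\sharp$. \qed

\subsection{Proof of Main Theorem}
Let $G$ be a group from Theorem~\ref{t:limit}. The Embedding Theorem places it in a finitely presented residually finite group $G^\sharp$, which is non-exact because $G$ is. The inclusion of $G$ is a coarse embedding. So for Type I the group $G^\sharp$ does not embed coarsely into any uniformly curved Banach space, which proves (1). For Type II it embeds coarsely into Hilbert space, which proves (2). \qed

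\begin{thebibliography}{AGM16}

\bibitem[AGM16]{AGM} I.~Agol, D.~Groves, J.~F.~Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016), e1.

\bibitem[AG\v S12]{AGS} G.~Arzhantseva, E.~Guentner, J.~\v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012), 22--36.

\bibitem[AT15]{AT} G.~Arzhantseva, R.~Tessera, \emph{Relative expanders}, Geom. Funct. Anal. 25 (2015), 317--341.

\bibitem[Bau73]{Bau} G.~Baumslag, \emph{Subgroups of finitely presented metabelian groups}, J. Austral. Math. Soc. 16 (1973), 98--110.

\bibitem[Ben73]{Ben} C.~H.~Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

\bibitem[BO08]{BO} N.~P.~Brown, N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[DG03]{DG} M.~Dadarlat, E.~Guentner, \emph{Constructions preserving Hilbert space uniform embeddability of discrete groups}, Trans. Amer. Math. Soc. 355 (2003), 3253--3275.

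\bibitem[DK18]{DK} T.~Delabie, A.~Khukhro, \emph{Box spaces of the free group that neither contain expanders nor embed into a Hilbert space}, Adv. Math. 336 (2018), 70--96.

\bibitem[Gro03]{Gro} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem[Gru15]{Gru} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015), 2051--2078.

\bibitem[GS18]{GS} D.~Gruber, A.~Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018), 2501--2552.

\bibitem[Gue14]{Gue} E.~Guentner, \emph{Permanence in coarse geometry}, in: Recent progress in general topology III, Atlantis Press, 2014, 507--533.

\bibitem[HW08]{HW} F.~Haglund, D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem[Hal49]{Hall} M.~Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949), 421--432.

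\bibitem[Hig61]{Hig} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem[KMS17]{KMS} O.~Kharlampovich, A.~Myasnikov, M.~Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. 7 (2017), 309--352.

\bibitem[Lub94]{Lub} A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

\bibitem[LS77]{LS} R.~C.~Lyndon, P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mar82]{Mar} G.~A.~Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica 2 (1982), 71--78.

\bibitem[Osa18]{Osa18} D.~Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. 28 (2018), 509--517.

\bibitem[Osa20]{Osa20} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191.

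\bibitem[Pis10]{Pis} G.~Pisier, \emph{Complex interpolation between Hilbert, Banach and operator spaces}, Mem. Amer. Math. Soc. 208 (2010), no.~978.

\bibitem[PS70]{PS} R.~T.~Powers, E.~St{\o}rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970), 1--33.

\bibitem[Rau21]{Rau} E.~Rauzy, \emph{Obstruction to a Higman embedding theorem for residually finite groups with solvable word problem}, J. Group Theory 24 (2021), 445--452.

\bibitem[Sap14]{Sap} M.~Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014), 1--42.

\bibitem[Wil11]{Wil} R.~Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011), 377--384.

\bibitem[Wis21]{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\bibitem[Yu00]{Yu} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.

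\end{thebibliography}

\end{document}
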